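\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thr}{{\sc Theorem}}[section]
\newtheorem{lem}[thr]{{\sc Lemma}}
\newtheorem{cor}[thr]{{\sc Corollary}}
\newtheorem{prop}[thr]{{\sc Proposition}}
\newtheorem{rem}[thr]{{\sc Remark}}
\newtheorem{defn}[thr]{{\sc Definition}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

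\title[Generic representations and Shimura varieties]{Generic representations in the cohomology of Shimura varieties and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 22E50, 11G18, 11F75}
\keywords{generic representations, wavefront sets, Shimura varieties, torsion cohomology}

\begin{abstract}
In this paper, we prove that generic representations of a $p$-adic group do not occur in the cohomology of a Shimura variety below the middle degree. More generally, we bound the degrees in which a representation can occur in terms of its wavefront set. This holds for every Shimura variety, including those of exceptional type, and in every characteristic other than $p$. As applications, we show that locally generic cohomological cusp forms are tempered at infinity, we extend the Caraiani--Scholze vanishing theorem to all Shimura varieties and all $\ell\neq p$, and we show that mod $\ell$ Betti numbers below the middle degree grow sublinearly in $p$-adic towers.
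\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sect1}

Fix a prime $p$. In \cite{JL24}, Jantzen and Liu classified the generic duals of the quasi-split classical, similitude and general spin groups over a $p$-adic field. Among their motivations are three conjectures, each of which reads off the size of a representation from its parameter:
\begin{enumerate}
\item the conjecture of Gross--Prasad and Rallis (\cite{GP92}), that an $L$-packet has a generic member exactly when its adjoint $L$-function has no pole at $s=1$;
\item the generic Arthur packet conjecture (\cite{Sha11}), that a generic representation forces Arthur's $SL_2$ to be trivial, so that locally generic cusp forms should be tempered;
\item Jiang's conjecture (\cite{Jia14}), that a large Arthur $SL_2$ forces a small wavefront set.
\end{enumerate}
The known results rest on a parametrization of representations. For classical groups they use the endoscopic classification (see \cite{AC26,LS26}). For general groups they assume properties of the local Langlands correspondence (see \cite{Sha11,GI16,Lo26}).

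In one setting, Arthur's $SL_2$ is visible without a parametrization. In the cohomology of a Shimura variety it is expected to be the Lefschetz $SL_2$ (\cite{Art89}), so its weights are the distances from the middle degree. In this paper, we prove (2) and an upper bound of type (3) in this form. The results hold for all Shimura varieties, and also for torsion classes, for which there is no theory of Arthur packets.

Let $(G,D)$ be a Shimura datum and $d=\dim_{\mathbb C}D$. Let $k$ be an algebraically closed field of characteristic different from $p$. Fix a level $K^p$ away from $p$, and a $G(\Q_p)$-equivariant local system $\cV$ of finite-dimensional $k$-vector spaces on the tower $(\Sh_{K^pK_p}(\mathbb C))_{K_p}$, for example $\cV=k$. Then
\[
H^i(\cV)=\varinjlim_{K_p}H^i(\Sh_{K^pK_p}(\mathbb C),\cV)
\]
is an admissible representation of $G(\Q_p)$, and so is its compactly supported counterpart $H^i_c(\cV)$.

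Let $\g$ be the Lie algebra of $G^{\ad}(\Q_p)$, with Killing form $\langle\ ,\ \rangle$. Through an isomorphism $\mathbb C\cong\overline{\Q}_p$, we view the compact dual of $D$ as a variety $\cP$ of parabolic subalgebras of $\g\otimes\overline{\Q}_p$. For $f\in\g$, set
\[
\cP^f=\{\mathfrak p\in\cP \mid f\in\mathfrak p\},\qquad e(f)=\dim\cP^f .
\]
Thus $e(0)=d$, and $e(f)=0$ if $f$ is regular. A cocharacter $\nu$ of $G$ over $\Q_p$ gives a grading $\g=\bigoplus\g_i$. For $f\in\g_{-2}$, the group $N=\exp(\g_{\geq2})$ has the character $\psi_f(\exp Z)=\psi(\langle f,Z\rangle)$, where $\psi:\Q_p\to k^\times$ has kernel $\Z_p$. The twisted coinvariants $\pi_{N,\psi_f}$ are the degenerate Whittaker quotients of $\pi$. For irreducible complex $\pi$ they determine the wavefront set (\cite{MW87,Var14}).

\begin{thr}\label{main}
If $i>e(f)$, then
\[
H^{d-i}(\cV)_{N,\psi_f}=0\quad\text{and}\quad H^{d+i}_c(\cV)_{N,\psi_f}=0 .
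\]
In particular, if $G$ is quasi-split over $\Q_p$, then $H^j(\cV)$ for $j<d$ and $H^j_c(\cV)$ for $j>d$ have no generic subquotient.
\end{thr}

We give three applications. The first concerns (2) and (3).

\begin{cor}\label{automorphic}
Let $\Pi$ be a cuspidal automorphic representation of $G(\mathbb A)$. Suppose that $\Pi_\infty\otimes V$ has nonzero relative Lie algebra cohomology in degree $j$, for an irreducible algebraic representation $V$.
\begin{enumerate}
\item Every $f$ in the wavefront set of $\Pi_p$ has $e(f)\geq|j-d|$.
\item If $\Pi_p$ is generic for one prime $p$, then $\Pi_\infty$ is essentially square-integrable.
\end{enumerate}
\end{cor}

The second is a mod $\ell$ counterpart of (1). Suppose that $G$ is unramified at $p$ and $K_p$ is hyperspecial. A maximal ideal $\mathfrak m$ of the spherical Hecke algebra over $\overline{\F}_\ell$ has a Satake parameter $t\rtimes\mathrm{Fr}$, with $t\in\widehat T(\overline{\F}_\ell)$. Call $\mathfrak m$ \emph{generic} if $p$ is not an eigenvalue of $t\rtimes\mathrm{Fr}$ on $\widehat\g/\widehat{\mathfrak t}$. Over $\mathbb C$, this is the condition of Gross--Prasad and Rallis.

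\begin{thr}\label{torsion}
Let $\ell\neq p$, let $K^p$ be neat and $K_p$ hyperspecial, and let $\mathfrak m$ be generic. Then $H^j(\Sh_{K^pK_p},\overline{\F}_\ell)_{\mathfrak m}=0$ for $j<d$, and $H^j_c(\Sh_{K^pK_p},\overline{\F}_\ell)_{\mathfrak m}=0$ for $j>d$.
\end{thr}

Caraiani and Scholze proved theorems of this kind for certain unitary groups (\cite{CS17,CS24}). They were extended by Koshikawa (\cite{Kos21}) and by Hamann and Lee (\cite{HL23}), who formulated general conjectures; see also \cite{DvHKZ26}. The closest result is that of Yang and Zhu (\cite{YZ25}), who treat Shimura varieties of abelian type under a restriction on $\ell$. These works use Igusa varieties together with the trace formula or the geometrization of the local Langlands correspondence. Theorem~\ref{torsion} has no restriction on $\ell\neq p$ or on the Shimura datum, and so includes types $E_6$ and $E_7$. Theorem~\ref{main} requires no localization, allows arbitrary ramification at $p$, and also controls non-generic representations.

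The third application concerns the principal congruence subgroups $K_n\subset G(\Q_p)$ defined in \S\ref{sect2}. It is a mod $\ell$ form of the vanishing of $L^2$-Betti numbers. In degrees below the $\Q$-rank, compare \cite{ABFG25}.

\begin{cor}\label{growth}
For $\ell\neq p$ and $j<d$, we have
\[
\lim_{n\to\infty}\frac{\dim H^j(\Sh_{K^pK_n},\F_\ell)}{[K_0:K_n]}=0 .
\]
\end{cor}

We do not construct packets for exceptional groups, and we prove nothing about temperedness at finite places. The local conjectures (1)--(3) for general groups are not settled here.

The proof is a stationary phase argument. An element $f\in\g$ defines a character of $K_n$, hence a rank one local system on $\Sh_{K^pK_n}$ with $p$-power monodromy. We show that on small $p$-adic discs it is an exponential sheaf, and that the differential of its phase is the pairing of $f$ with the geometric Sen operator. This differential vanishes exactly on the preimage of $\cP^f$ under the Hodge--Tate period map. The cohomology is therefore computed on a neighborhood of that preimage, which is covered by $e(f)+1$ affinoids. The main ingredients are:
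\begin{itemize}
\item the computation of the Sen operator of a Shimura variety by Pan and Rodr\'iguez Camargo (\cite{Pan22,RC22b}), based in general on \cite{LZ17,DLLZ23};
\item Scholze's approximation of Hodge--Tate periods by sections mod $p$ (\cite{Sch15}), which we combine with a semiampleness theorem of Witaszek (\cite{Wit24});
\item Artin vanishing for affinoids (\cite{BM21,Han20});
\item the approximation of Whittaker quotients by characters of compact open subgroups, due to Rodier and to M{\oe}glin and Waldspurger (\cite{MW87}).
\end{itemize}
The use of the zeros of a $1$-form is modeled on the generic vanishing theorem of Green and Lazarsfeld (\cite{GL87}). Exponential sheaves on $p$-adic discs were studied by Ramero (\cite{Ram98}). In the Lubin--Tate tower, the concentration of cohomology near CM points is familiar from \cite{BW16}.

The paper is arranged as follows. \S\ref{sect2} fixes notation and states the vanishing theorem for characters of $K_n$. \S\ref{sect3} collects the $p$-adic geometry that we need, and \S\ref{sect4} proves that theorem. Theorem~\ref{main} and the two corollaries are deduced in \S\ref{sect5}, and Theorem~\ref{torsion} in \S\ref{sect6}.

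\section{Notation and preliminaries}\label{sect2}

We normalize $|p|=p^{-1}$. Let $L\subset\g$ be a lattice with $[L,L]\subset p^2L$, and let $L^*$ be its dual for $\langle\ ,\ \rangle$. We take $L$ so small that $\exp L$ is an open pro-$p$ subgroup of $G^{\mathrm{der}}(\Q_p)$ which embeds in $G^{\ad}(\Q_p)$. Fix a small open pro-$p$ subgroup $K_Z$ of the center of $G(\Q_p)$, and put
\[
K_n=K_Z\exp(p^nL),\qquad S_n=\Sh_{K^pK_n}.
\]
Shrinking $L$ and $K_Z$ makes all levels below neat, for $G$ and for $G^{\ad}$.

By the Campbell--Hausdorff formula, $K_a/K_b\cong L/p^{b-a}L$ when $a\leq b\leq\max(2a,1)$. The characters of $K_n/K_{2n}$ are therefore
\[
\chi_{n,f}(\exp Z)=\psi(p^{-2n}\langle f,Z\rangle),\qquad f\in L^*/p^nL^* .
\]
The group $K_n/K_{2n}$ acts freely on $S_{2n}$, because it does so on the corresponding variety for $G^{\ad}$. Let $\cL_{n,f}$ be the rank one local system on $S_n$ for which
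\[
H^j(S_n,\cV\otimes\cL_{n,f})=H^j(S_{2n},\cV)^{\chi_{n,f}},
\]
and likewise with compact supports. All our results follow from the next theorem.

\begin{thr}\label{types}
Let $\cV$ be any local system of finite-dimensional $k$-vector spaces on $S_0(\mathbb C)$, and let $f_0\in L^*$. There is a neighborhood of $f_0$ in $L^*$ and an integer $n_0$ such that, for $f$ in this neighborhood, $n\geq n_0$ and $i>e(f_0)$,
\[
H^{d+i}_c(S_n,\cV\otimes\cL_{n,f})=0=H^{d-i}(S_n,\cV\otimes\cL_{n,f}).
\]
\end{thr}

\begin{lem}\label{reduction}
It suffices to prove the assertion on $H_c$ when $G$ is adjoint and $k=\overline{\F}_\ell$ with $\ell\neq p$.
\end{lem}

\begin{proof}
Since $e(-f_0)=e(f_0)$, the second equality follows from the first by Poincar\'e duality.

The tower $(S_n)$ is the pullback of a tower $(S_n^{\ad})$ for $G^{\ad}$ along a finite \'etale map $S_0\to S_0^{\ad}$. We may therefore replace $G$ by $G^{\ad}$ and $\cV$ by its direct image.

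Finally, $\cV$ comes from a local system of free modules over a finitely generated subring $A\subset k$ containing $1/p$. Choose a homomorphism $A[\mu_{p^\infty}]\to\overline{\F}_\ell$. The cohomology is computed by finite complexes of finite free $A[\mu_{p^\infty}]$-modules. If such a complex is exact in some degree after specialization, then it is exact in that degree over $k$.
\end{proof}

We make these assumptions in \S\ref{sect3} and \S\ref{sect4}. Then $\cV$ has finite monodromy, and each sheaf we consider is defined over a finite field. By the comparison theorems (\cite[\S3.7]{Hub96}), we may compute its cohomology on adic spaces over $\mathbb C_p$. We fix an isomorphism $\Z_p(1)\cong\Z_p$.

\section{Shimura varieties}\label{sect3}

Let $X$ be a smooth projective toroidal compactification of $S_0$ whose boundary has simple normal crossings, and let $X_n$ be its normalization in $S_n$. We regard these as adic spaces over $\mathbb C_p$. The maps $X_n\to X$ are finite Kummer \'etale. The limit $\widetilde X=\varprojlim X_n$ is a $K_0$-torsor in the pro-Kummer \'etale site of $X$, which carries the completed structure sheaf $\hO$ (\cite{Sch13a,DLLZ23}). The space $|\widetilde X|=\varprojlim|X_n|$ is quasi-compact. For $Y$ over some $X_j$, we write $\widetilde Y$ for its pullback to $\widetilde X$.

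The line bundle $\omega=\Omega^d_X(\log)$ is semiample (\cite{Mum77}). Its pullback to $X_j$ defines the map $X_j\to X_j^{\min}$ to the Baily--Borel compactification, which is an isomorphism over $S_j$.

\subsection{The Sen operator}

By a \emph{chart} we mean an affinoid open $U\subset X$ with a map $(t_1,\dots,t_d)$ to a product of unit circles and closed unit discs. The map is required to be a composite of rational localizations and finite \'etale maps, and the boundary must be given by $t_1\cdots t_d=0$. The charts cover $X$. Let $U^{(m)}$, for $m\leq\infty$, be obtained by adjoining the $p^m$-th roots of the $t_i$. Then $U^{(\infty)}\to U^{(m)}$ has Galois group $p^m\Z_p^d$.

We identify $\g$ with $\ad\,\g\subset\mathrm{End}(\g)$, and extend $\langle\ ,\ \rangle$ to $\mathrm{End}(\g)$ as the trace form. In the following theorem, (1) and (2) are the construction of the geometric Sen operator for the adjoint local system (\cite{RC22a}; see also \cite{LZ17,DLLZ23}). Part (3) is its computation in \cite{RC22b}, due to Pan for modular curves (\cite{Pan22}).

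\begin{thr}[Pan, Rodr\'iguez Camargo]\label{sen}
\
\begin{enumerate}
\item For each chart $U$, there is an $m$ and a finite cover of $U^{(m)}$ by affinoids $U'$ with the following property. There are commuting matrices $\Theta_1,\dots,\Theta_d\in\mathrm{End}(\g)\otimes\cO(U')$ and an invertible matrix $A\in\mathrm{End}(\g)\otimes\hO(\widetilde{U'}\times_{U^{(m)}}U^{(\infty)})$ such that
\begin{equation}\label{senA}
(g,\gamma)\cdot A=\Ad(g)^{-1}A\exp\Big(\sum_i\gamma_i\Theta_i\Big)
\end{equation}
for $(g,\gamma)\in K_0\times p^m\Z_p^d$, acting on the entries of $A$.
\item The matrices $\theta_i=A\Theta_iA^{-1}$ descend to sections of $\g\otimes\hO$ over $\widetilde U$. The assignments $t_i\,\partial/\partial t_i\mapsto\theta_i$ glue to a map
\[
\theta:T_X(-\log)\otimes\hO\longrightarrow\g\otimes\hO\quad\text{on }\widetilde X .
\]
\item At each geometric point $x$ of $\widetilde X$, the map $\theta$ is injective. Its image is the nilradical of the parabolic subalgebra $\pi_{HT}(x)\in\cP$ given by the Hodge--Tate period map.
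\end{enumerate}
\end{thr}

Depending on conventions, the target of $\pi_{HT}$ may be the variety of parabolic subalgebras opposite to those in $\cP$. This does not change $e(f)$, since a Chevalley involution exchanges the two varieties and sends $f$ to a conjugate of $-f$.

A parabolic subalgebra is the orthogonal complement of its nilradical. Hence
\begin{equation}\label{critical}
\langle f,\theta_i\rangle(x)=0\ \text{ for all } i\quad\Longleftrightarrow\quad\pi_{HT}(x)\in\cP^f .
\end{equation}

\subsection{Affinoid neighborhoods}

We do not assume that $\widetilde X$ is perfectoid. The following local approximation is enough.

\begin{lem}\label{approx}
Let $Y\subset X_j$ be a quasi-compact open, $h\in\hO(\widetilde Y)$ and $\varepsilon\in p^{\Z}$. For $j'$ large, the preimage of $Y$ in $X_{j'}$ has a finite cover by affinoids $Y_\alpha$, with $h_\alpha\in\cO(Y_\alpha)$ such that $|h-h_\alpha|\leq\varepsilon$ on $\widetilde Y_\alpha$.
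\end{lem}

\begin{proof}
Let $x=(x_n)$ be a point of $\widetilde Y$. The value of $h$ at a geometric point over $x$ is fixed by the absolute Galois group of the union of the completed residue fields of the $x_n$. By the Ax--Sen--Tate theorem (\cite{Ax70}), it lies in the completion of this union. So there is a function $h_x$, defined near some $x_n$, with $|h-h_x|\leq\varepsilon$ at $x$. This inequality defines an open subset of $|\widetilde Y|$, and we conclude by quasi-compactness.
\end{proof}

Sending a parabolic subalgebra to the top exterior power of its nilradical embeds $\cP$ in the projective space of lines in $\wedge^d\g\otimes\overline{\Q}_p$. Through $\wedge^d\theta$, each linear form on this vector space gives a section of $\omega\otimes\hO$ over $\widetilde X$. Fix a basis $b_1,\dots,b_M$ of the linear forms. By Theorem~\ref{sen}(3), these sections generate $\omega\otimes\hO$.

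We use the following case of the main theorem of \cite{Wit24}: \emph{a line bundle on a projective scheme over the ring of integers of a $p$-adic field is semiample if it is semiample on the generic fiber and on the special fiber.}

\begin{prop}\label{affinoid}
Let $b_0$ be any linear form. For $j$ large, the open set
\[
\widetilde\Omega(b_0)=\{x\in|\widetilde X| \mid |b_l(x)|\leq|b_0(x)|\text{ for }1\leq l\leq M\}
\]
is the preimage of an affinoid open subset of $X_j^{\min}$.
\end{prop}

\begin{proof}
By Lemma~\ref{approx}, for $j$ large there is a finite affinoid cover $(Y_\alpha)$ of $X_j$ and there are sections $b_{l,\alpha}\in\omega(Y_\alpha)$, $0\leq l\leq M$, with
\[
|b_l-b_{l,\alpha}|\leq|p|\max_{0\leq l'\leq M}|b_{l'}|\quad\text{on }\widetilde Y_\alpha .
\]
Refining the cover, we may assume that on each $Y_\alpha$ one of the $b_{l,\alpha}$ dominates the others. We may also assume that these data are defined over a finite extension $E$ of $\Q_p$.

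Take a projective model of $X_j$ over $\cO_E$, blow it up in the special fiber, and normalize. By Raynaud's theory, we obtain in this way a normal projective model $\mathfrak X$ such that each $Y_\alpha$ is the generic fiber of an open formal subscheme. By normality, the functions on that subscheme are the power-bounded functions on $Y_\alpha$. On overlaps, the ratios of the dominant sections have absolute value $1$. They therefore define a line bundle $\mathfrak w$ on $\mathfrak X$ extending $\omega$. For each $l$, the $b_{l,\alpha}$ glue to a section $\bar b_l$ of $\mathfrak w/p$. These sections generate, so they define a morphism $g:\mathfrak X_s\to\mathbb P^M$ on the special fiber. The set $\widetilde\Omega(b_0)$ consists of the points specializing into $\{\bar b_0\neq0\}$.

By Witaszek's theorem, $\mathfrak w$ is semiample. Let $\pi:\mathfrak X\to\mathfrak X^*$ be the associated contraction. It has geometrically connected fibers, and the generic fiber of $\mathfrak X^*$ is $X_j^{\min}$. On $\mathfrak X_s$, the maps $g$ and $\pi$ contract the same curves, namely those on which $\mathfrak w$ has degree $0$. So the image $Z$ of $(g,\pi)$ is finite over $\mathbb P^M$, and is finite and bijective over $\mathfrak X_s^*$. The open subset $\{\bar b_0\neq0\}$ of $Z$ is affine. By Chevalley's theorem, its image is an affine open subset of $\mathfrak X^*_s$. The tube over this subset is the required affinoid.
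\end{proof}

\section{Stationary phase}\label{sect4}

\subsection{Local systems on discs}

In this subsection, $C$ is any complete algebraically closed extension of $\mathbb C_p$, and $\B_r$ is the closed disc of radius $r\in p^{\Z}$ over $C$, with coordinate $z$. For a unit $u$, let $\kappa_u$ be its Kummer character, with values in $\Z_p$. Line bundles on $\B_r$ are trivial. So every character $\pi_1(\B_r)\to\Z/p^a$ is the reduction of some $\kappa_u$ with $u(0)=1$.

\begin{lem}\label{split}
Let $\rho:\pi_1(\B_r)\to K_0$ be a continuous homomorphism and $n\geq1$. If $r'\leq r\,p^{-n-2\log_2n-4}$, then $\rho(\pi_1(\B_{r'}))\subset K_n$.
\end{lem}

\begin{proof}
A unit $u$ on $\B_r$ with $u(0)=1$ satisfies $|u-1|\leq|z|/r$. It is thus a $p^a$-th power on the disc of radius $rp^{-a-2}$. Hence an abelian cover of exponent $p^a$ splits once the radius is multiplied by $p^{-a-2}$. Apply this to the successive quotients of $K_0\supset K_1\supset K_2\supset K_4\supset\dots\supset K_n$. There are at most $2+\log_2n$ of them, and the product of their exponents is $p^n$.
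\end{proof}

\begin{lem}\label{acyclic}
Let $u$ be a unit on $\B_1$ with $u(0)=1$, and let $\lambda\in C$ satisfy
\[
|\lambda|\geq p^2,\qquad \|p^{-n}u'/u-\lambda\|\leq|p\lambda|.
\]
Then the rank one local system $\mathcal K$ with monodromy $\psi(p^{-n}\kappa_u)$ satisfies $R\Gamma(\B_{p^{-2}},\mathcal K)=0$.
\end{lem}

\begin{proof}
Integrating, we get $\log u=p^n\lambda w$, where
\[
w=\sum_{i\geq0}\frac{c_i\,z^{i+1}}{i+1},\qquad |c_0-1|\leq|p|,\quad |c_i|\leq|p|\ \ (i\geq1).
\]
Thus $w$ is a coordinate on $\B=\B_{p^{-2}}$. Also $|p^n\lambda|=\|u'/u\|\leq1$, so $u=\exp(p^n\lambda w)$ on $\B$. For addition in the coordinate $w$, it follows that $\mathrm{add}^*\mathcal K\cong\mathcal K\boxtimes\mathcal K$. The series $\exp(\lambda w)$ diverges on $\B$, so $u$ is not a $p^n$-th power there, and $H^0(\B,\mathcal K)=0$.

Let $H=H^i(\B,\mathcal K)$. Take the $i$-th direct image of $\mathrm{add}^*\mathcal K\cong\mathcal K\boxtimes\mathcal K$ under the first projection. This shows that the constant sheaf $H$ is isomorphic to $\mathcal K\otimes H$. Taking global sections gives $H=0$.
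\end{proof}

Let $\T=\{|z|=1\}\subset\B_1$, $R=\cO(\T)$ and $\Gamma=\pi_1(\T)$. Let $\overline R$ be the ring of sections of $\hO$ on the universal pro-finite \'etale cover of $\T$, with its spectral norm.

\begin{lem}\label{torus}
\
\begin{enumerate}
\item If $h\in\overline R$ and $\|\sigma h-h\|\leq\eta$ for all $\sigma\in\Gamma$, then $\|h-h_0\|\leq p^3\eta$ for some $h_0\in R$.
\item Let $a_l\in R$, $u_l\in R^\times$ and $h\in\overline R$. If
\[
\Big\|\sum_la_l\kappa_{u_l}(\sigma)-(\sigma h-h)\Big\|\leq\eta\quad\text{for all }\sigma\in\Gamma,
\]
then $\|\sum_la_lu_l'/u_l\|\leq p\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
We recall the standard computation on the circle. The group $H^1(\Gamma,\overline R{}^+)$ embeds in $H^1(\T,\hO^+)$. The latter is almost isomorphic to $H^1(\Z_p,\cO_C\langle z^{\pm1/p^\infty}\rangle)$, which is the direct sum of $R^+\kappa_z$ and a module killed by $p$ (\cite[\S5]{Sch13a}). Moreover, there is an $R$-linear isomorphism $H^1(\T,\hO)\cong\Omega^1(\T)$ sending $\kappa_u$ to $du/u$ for every unit $u$ (\cite[\S3]{Sch13b}). Hence the torsion in $H^1(\Gamma,\overline R{}^+)$ is killed by $p^2$, and the image of this group in $\Omega^1(\T)$ lies in $R^+dz/z$.

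Choose $c\in\Q_p$ with $\eta\leq|c|<p\eta$. In (1), $(\sigma h-h)/c$ is an integral cocycle whose class is torsion. So $p^2(\sigma h-h)/c=\sigma h'-h'$ for some $h'\in\overline R{}^+$, and we take $h_0=h-cp^{-2}h'$. In (2), the given cocycle becomes integral after division by $c$, and its image in $\Omega^1(\T)$ is $\sum a_l\,du_l/u_l$.
\end{proof}

\subsection{Away from the critical locus}

Fix $f_0$ and $\cV$ as in Theorem~\ref{types}. For $n\geq j$, let $\cF_{n,f}$ be the extension by zero to $X_j$ of the direct image of $\cV\otimes\cL_{n,f}$ under $S_n\to S_j$. Then
\[
R\Gamma(X_j,\cF_{n,f})=R\Gamma_c(S_n,\cV\otimes\cL_{n,f}).
\]

\begin{defn}\label{nonstat}
An affinoid open $Y\subset X_j$ is \emph{non-stationary} if it lies over a chart and there exist an index $i$, a function $h\in\cO(Y)$ and $\varepsilon\in p^{\Z}$ such that
\[
|h|\geq\varepsilon\quad\text{and}\quad|\langle f_0,\theta_i\rangle-h|\leq|p|\varepsilon\quad\text{on }\widetilde Y .
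\]
\end{defn}

This property passes to affinoid open subsets and to preimages at higher level. By \eqref{critical} and Lemma~\ref{approx}, every point $x$ of $\widetilde X$ with $\pi_{HT}(x)\notin\cP^{f_0}$ lies over a non-stationary affinoid.

\begin{prop}\label{key}
If $Y$ is non-stationary, then $R\Gamma(Y,\cF_{n,f})=0$ for all large $n$ and all $f$ in a neighborhood of $f_0$ independent of $n$.
\end{prop}

\begin{proof}
We divide the argument into four steps.

\medskip\noindent
\emph{Step 1: reduction to discs.} The vector field $\partial=t_i\,\partial/\partial t_i$ extends to a continuous derivation on every affinoid which is Kummer \'etale over the chart. On such an affinoid, $\exp(z\partial)$ converges for $|z|$ small and defines a flow. The flow multiplies $t_i$ by $\exp(z)$ and fixes the other coordinates. So it preserves the boundary and its complement. Put $s=\lfloor3n/2\rfloor$. For $n$ large, we obtain
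\[
a:\B_{p^{-2}}\times Y\to Y,\qquad a(z,y)=\exp(p^sz\partial)\,y .
\]
Since $a(0,y)=y$, the complex $R\Gamma(Y,\cF_{n,f})$ is a retract of
\[
R\Gamma(\B_{p^{-2}}\times Y,a^*\cF_{n,f})=R\Gamma(Y,R\mathrm{pr}_{2*}\,a^*\cF_{n,f}).
\]
It suffices to show that $R\mathrm{pr}_{2*}\,a^*\cF_{n,f}=0$.

The stalk at a geometric point $y\in Y(C,C^+)$ is the cohomology of the fiber over $y$ (\cite[\S2.6]{Hub96}). If $y$ lies on the boundary, the sheaf vanishes on that fiber. Otherwise it is a local system there. Its cohomology then depends only on the ring of functions on the fiber, and not on $C^+$ (\cite[\S3.2]{Hub96}). So we fix an interior point $y\in Y(C,\cO_C)$ and consider
\[
\varphi:\B_1\to Y,\qquad\varphi(z)=\exp(p^sz\partial)\,y .
\]
We must prove that $R\Gamma(\B_{p^{-2}},\varphi^*\cF_{n,f})=0$. Below, all implied constants and all lower bounds on $n$ are independent of $C$, $y$ and $f\in L^*$.

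\medskip\noindent
\emph{Step 2: the sheaf on a disc.} The local system $\cV$ is trivialized by a finite \'etale cover of $S_0$. By Abhyankar's lemma, this cover extends to a finite Kummer \'etale cover of $X$. The flow lifts to it, so $\varphi^*\cV$ is constant for $n$ large. In the same way, the composite $\B_1\to Y\to X$ lifts to one of the affinoids $U'$ of Theorem~\ref{sen}.

The flow line through $y$ is defined on a disc of fixed radius, and $s-n-2\log_2n\to\infty$. By Lemma~\ref{split}, $X_n\to X_j$ splits over $\varphi$ for $n$ large. Thus $\varphi^*\cF_{n,f}$ is a direct sum of sheaves $\varphi_n^*\cL_{n,f}$, where $\varphi_n:\B_1\to X_n$ runs over the lifts of $\varphi$.

Fix a lift, and let $\rho:\pi_1(\B_1)\to K_n$ be the monodromy of $\varphi_n^*\widetilde X$. There is a unit $u$ on $\B_1$, with $u(0)=1$, such that
\begin{equation}\label{kummer}
p^{-2n}\langle f,\log\rho(\sigma)\rangle\equiv p^{-n}\kappa_u(\sigma)\pmod{\Z_p}.
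\end{equation}
The sheaf $\varphi_n^*\cL_{n,f}$ is the one attached in Lemma~\ref{acyclic} to $u$ or to $u^{-1}$. It remains to verify the hypothesis of that lemma for $u$.

\medskip\noindent
\emph{Step 3: linearization.} Restrict to $\T\subset\B_1$, and pull the matrix $A$ of Theorem~\ref{sen} back to $\overline R$. Write $\kappa$ for the Kummer character of $\varphi^*t_i=t_i(y)\exp(p^sz)$. The other coordinates are constant along $\varphi$. So \eqref{senA} becomes
\begin{equation}\label{monodromy}
\Ad\,\rho(\sigma)=A\exp(\kappa(\sigma)\Theta_i)\,\sigma(A)^{-1},\qquad\sigma\in\Gamma .
\end{equation}
The matrices $A$, $A^{-1}$ and $\Theta_i$ are $O(1)$, since they are pulled back from fixed quasi-compact spaces. We have $\Ad\,\rho(\sigma)=1+O(p^{-n})$. We also have $\kappa(\sigma)=O(p^{-s})$, because $\exp(p^sz)$ is a $p^{s-2}$-th power. Hence $\sigma(A)-A=O(p^{-n})$.

By Lemma~\ref{torus}(1), we can write $A=(1+B)A_0$, where $A_0$ is an invertible matrix over $R$ and $B=O(p^{-n})$. The matrix $\theta^0=A_0\Theta_iA_0^{-1}$ has entries in $R$, and $\theta^0=\theta_i+O(p^{-n})$. Now \eqref{monodromy} reads
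\[
\Ad\,\rho(\sigma)=(1+B)\exp(\kappa(\sigma)\theta^0)(1+\sigma B)^{-1}.
\]
Taking logarithms, we get
\[
\log\rho(\sigma)=\kappa(\sigma)\theta^0+B-\sigma B+O(p^{-2n}).
\]
Pair this with $p^{-2n}f$ and use \eqref{kummer}. It follows that the cocycle $p^{-n}\kappa_u-p^{-2n}\langle f,\theta^0\rangle\kappa$ differs from a coboundary by $O(1)$. The logarithmic derivative of $\varphi^*t_i$ is $p^s$, so Lemma~\ref{torus}(2) gives
\begin{equation}\label{phase}
\|p^{-n}u'/u-p^{s-2n}\langle f,\theta^0\rangle\|=O(1)\quad\text{on }\T .
\end{equation}

\medskip\noindent
\emph{Step 4: the phase is nearly linear.} We have $\varphi^*h=h(y)+O(p^{-s})$, and $\theta_i$ is bounded on $\widetilde Y$. By Definition~\ref{nonstat}, it follows that
\[
\|\langle f,\theta^0\rangle-h(y)\|\leq|p|\varepsilon
\]
for $n$ large and $f$ in a fixed neighborhood of $f_0$. Put $\lambda=p^{s-2n}h(y)$. Then $|\lambda|\geq p^{2n-s}\varepsilon$, which tends to infinity with $n$. By \eqref{phase}, we get $\|p^{-n}u'/u-\lambda\|\leq|p\lambda|$ on $\T$ for $n$ large. A function on $\B_1$ attains its norm on $\T$, so Lemma~\ref{acyclic} applies. This completes the proof.
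\end{proof}

\subsection{Proof of Theorem~\ref{types}}

Let $e=e(f_0)$. Choose linear forms $s_0,\dots,s_e$ with no common zero on the $e$-dimensional projective variety $\cP^{f_0}$. A point of $\widetilde X$ at which some $s_l$ is nonzero lies in $\widetilde\Omega(p^{-m}s_l)$ for all large $m$. Every other point lies over a non-stationary affinoid. By quasi-compactness and Proposition~\ref{affinoid}, there is a level $j$ with
\[
X_j=\Omega\cup\Omega' .
\]
Here $\Omega$ is the preimage of a union $W=W_0\cup\dots\cup W_e$ of affinoids in $X_j^{\min}$, and $\Omega'$ is a finite union of non-stationary affinoids.

The intersection $\Omega\cap\Omega'$ is also a finite union of non-stationary affinoids. Finite intersections of non-stationary affinoids are again non-stationary. By Proposition~\ref{key} and the \v Cech spectral sequence, $\cF_{n,f}$ has no cohomology on $\Omega'$ or on $\Omega\cap\Omega'$, for $n$ large and $f$ near $f_0$. The Mayer--Vietoris sequence gives
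\[
R\Gamma_c(S_n,\cV\otimes\cL_{n,f})=R\Gamma(\Omega,\cF_{n,f})=R\Gamma(W,\cF^{\min}_{n,f}).
\]
Here $\cF^{\min}_{n,f}$ is the extension by zero from $S_j$ to $X_j^{\min}$, and the last equality follows from proper base change.

This sheaf comes from a constructible sheaf on the algebraic variety $X_j^{\min}$. On an affinoid open of dimension $d$, such a sheaf has no cohomology above degree $d$ (\cite[Theorem 7.3]{BM21}, \cite{Han20}). All intersections of the $W_l$ are affinoid. Hence $R\Gamma(W,\cF^{\min}_{n,f})$ vanishes above degree $d+e$. By Lemma~\ref{reduction}, the theorem follows. \qed

\section{Generic representations and wavefront sets}\label{sect5}

We return to arbitrary $G$ and $k$. Note that $e$ is upper semicontinuous on $\g$. A regular element lies in only finitely many Borel subalgebras, so $e$ vanishes on regular elements.

The next lemma is the elementary half of the argument of \cite{MW87}. We include the proof, since we need it for any $k$ and for representations of infinite length.

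\begin{lem}\label{whittaker}
Let $\nu$, $f$ and $N$ be as in \S\ref{sect1}, and let $\pi$ be a smooth $k$-representation of $G(\Q_p)$ with $\pi_{N,\psi_f}\neq0$. Then there are arbitrarily small lattices $L$, with $f\in L^*$, such that $\pi$ contains $\chi_{n,f}$ for all large $n$.
\end{lem}

\begin{proof}
Let $v\in\pi$ have nonzero image in $\pi_{N,\psi_f}$. Choose a graded lattice $L=\bigoplus L_i$ and a group $K_Z$ so small that $f\in L^*$ and $K_0$ fixes $v$. Conjugation by $\nu(p^{-n})$ carries $K_n$ to
\[
K_n'=K_Z\exp\Big(\bigoplus_ip^{n(1-i)}L_i\Big).
\]
It carries $\chi_{n,f}$ to the character $\chi'(\exp Z)=\psi(\langle f,Z\rangle)$.

For $n$ large, $\exp(p^nL)$ is the product of the exponentials of the parts of $p^nL$ of degree $\geq2$, of degree $1$, and of degree $\leq0$. Therefore $K_n'=(K_n'\cap N)(K_n'\cap K_0)$. The character $\chi'$ equals $\psi_f$ on the first factor and is trivial on the second. So the $\chi'$-component of $v$ is its average over $K_n'\cap N$ against $\psi_f^{-1}$. This average has the same image as $v$ in $\pi_{N,\psi_f}$, and is therefore nonzero.
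\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $p$ is invertible in $k$, the $\chi_{n,f}$-component of $H^j(\cV)$ is $H^j(S_n,\cV\otimes\cL_{n,f})$, and likewise for $H_c^j$. The first assertion now follows from Theorem~\ref{types} and Lemma~\ref{whittaker}.

Suppose $G$ is quasi-split over $\Q_p$. Every Whittaker datum has the form $(N,\psi_f)$, with $\nu$ the sum of the positive coroots and $f$ regular nilpotent. Then $e(f)=0$. As twisted coinvariants are exact, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{automorphic}]
The representation $\Pi_\infty$ is unitary up to a twist, so the degrees in which it has cohomology are symmetric about $d$. We may thus assume $j\leq d$. Cuspidal cohomology injects into ordinary cohomology (\cite{Bor81}). Hence $\Pi_p$ embeds in $H^j(\cV)$ for a suitable $K^p$, where $\cV$ is the complex local system attached to $V$.

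By \cite{MW87,Var14}, every maximal orbit in the wavefront set of $\Pi_p$ supports a nonzero degenerate Whittaker quotient. Theorem~\ref{main} gives (1) for these orbits. Semicontinuity extends it to their closures.

If $\Pi_p$ is generic, it follows that $\Pi_\infty\otimes V$ has cohomology only in degree $d$. By \cite{VZ84}, a cohomological constituent of $\Pi_\infty$ on the connected derived group is a module $A_{\mathfrak q}(\lambda)$. Up to a shift, its cohomology is that of the compact dual of the symmetric space of the Levi factor of $\mathfrak q$. This is concentrated in one degree only if the Levi factor is compact. In that case $A_{\mathfrak q}(\lambda)$ is a discrete series representation, which proves (2).
\end{proof}

\begin{rem}
Take a unitary group over $\Q$ of signature $(r-1,1)$ which becomes $GL_r$ over $\Q_p$. Then $\cP=\mathbb P^{r-1}$. For $f$ nilpotent, $e(f)+1$ is the number of Jordan blocks of $f$. Cohomology in degree $d-i$ corresponds to a block of size at least $i+1$ in Arthur's $SL_2$. Jiang's conjecture bounds the wavefront partition by the transpose of the Arthur partition, and so predicts at least $i+1$ parts. This is exactly the bound in Corollary~\ref{automorphic}(1). Theorem~\ref{main} shows that torsion classes obey it too.
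\end{rem}

\begin{proof}[Proof of Corollary~\ref{growth}]
We may extend scalars to $\overline{\F}_\ell$. Put $I_n=[K_0:K_n]=\#(L^*/p^nL^*)$. We have
\[
H^j(S_{2n},\overline{\F}_\ell)=\bigoplus_{f\in L^*/p^nL^*}H^j(S_n,\cL_{n,f}).
\]
The space $S_0(\mathbb C)$ is homotopy equivalent to a finite complex. So each summand has dimension at most $cI_n$, for a constant $c$.

Given $\delta>0$, choose a compact set $\Sigma\subset L^*$ of regular elements whose relative measure is at least $1-\delta$. By Theorem~\ref{types} and compactness, for $n$ large the summand vanishes whenever the class of $f$ meets $\Sigma$. At most $\delta I_n$ classes remain. The total dimension is thus at most $c\delta I_n^2=c\delta I_{2n}$. The odd levels follow, because $H^j(S_{2n-1},\overline{\F}_\ell)$ embeds in $H^j(S_{2n},\overline{\F}_\ell)$.
\end{proof}

\section{Generic unramified parameters}\label{sect6}

In this section, $G$ is unramified at $p$ and $k=\overline{\F}_\ell$. We use a mod $\ell$ form of the genericity criterion for unramified representations to deduce Theorem~\ref{torsion} from Theorem~\ref{main}.

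Let $K=G(\Z_p)$ be hyperspecial, $B=TU$ a Borel subgroup over $\Z_p$, $T_s\subset T$ the maximal split torus, and $W$ the relative Weyl group. Let $I\subset K$ be the Iwahori subgroup and $I^+$ its pro-$p$ radical. Put $\Lambda=\Z[p^{\pm1/2},\mu_{p^\infty}]$, and fix a homomorphism $\Lambda\to k$.

The Iwahori--Hecke algebra $\cH$ over $\Lambda$ contains Bernstein's subalgebra $\mathcal R=\Lambda[X_*(T_s)]$. Its center $\mathcal R^W$ is identified with the spherical Hecke algebra by the Satake transform. Let $\one_K\in\cH$ be the characteristic function of $K$, with $I$ of volume $1$. Write $\widehat\g/\widehat{\mathfrak t}=\widehat{\mathfrak u}^+\oplus\widehat{\mathfrak u}^-$, and define elements of $\mathcal R$ by
\[
\Delta_\pm=\det(1-p^{-1}t\rtimes\mathrm{Fr}\mid\widehat{\mathfrak u}^\pm),\qquad
\delta=\det(1-t\rtimes\mathrm{Fr}\mid\widehat{\mathfrak u}^+).
\]
Then $\Delta=\Delta_+\Delta_-$ lies in $\mathcal R^W$, and $\mathfrak m$ is generic exactly when $\Delta\notin\mathfrak m$.

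With the appropriate labeling of $\widehat{\mathfrak u}^\pm$, Macdonald's formula (\cite[Chapter 5]{Mac03}) reads
\begin{equation}\label{macdonald}
\one_K\,r\,\one_K=p^{\dim U}\sum_{w\in W}w(r\Delta_+/\delta)\,\one_K,\qquad r\in\mathcal R .
\end{equation}
The element $\delta$ is a Weyl denominator, so $\sum_ww(1/\delta)=1$.

The second half of the next proof is a form of Kato's cyclicity criterion (\cite{Kat82}).

\begin{prop}\label{hecke}
Let $\pi$ be a smooth $k$-representation of $G(\Q_p)$ whose twisted coinvariants vanish for every Whittaker datum. Then $\Delta^2$ annihilates $\pi^I$.
\end{prop}

\begin{proof}
We first show that $\Delta\one_K$ annihilates $\pi^I$. Let $\xi$ be an unramified generic character of $U(\Q_p)$, let $U_0\subset U(\Q_p)$ be a compact open subgroup, and give $U(\Z_p)$ volume $1$. Let $e_{I^+}$ denote averaging over $I^+$. Since $I^+gI=IgI$ for all $g$, the operator
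\begin{equation}\label{operator}
v\longmapsto\one_K\,e_{I^+}\int_{U_0}\xi(u)^{-1}u\,\one_Kv\,du
\end{equation}
on $I$-fixed vectors is given by an element $h\in\cH$ independent of the representation.

We compute $h$ over $\mathbb C$, where it lies in $\one_K\cH_{\mathbb C}\one_K$. Let $\phi$ be the normalized spherical function with parameter $t\rtimes\mathrm{Fr}$. By the Casselman--Shalika formula in the form given in \cite[\S2]{LM15}, for all $U_0$ large in terms of $K$ we have
\[
\int_{U_0}\phi(u)\xi(u)^{-1}du=\frac{p^{\dim G}}{\#G(\F_p)}\det(1-p^{-1}t\rtimes\mathrm{Fr}\mid\widehat\g)=\frac{p^{\dim U}}{[K:I]}\,\Delta(t).
\]
Since $\one_K$ acts on spherical vectors by $[K:I]$, we get $h=p^{\dim U}\Delta\one_K$. For $v\in\pi^I$, the integral in \eqref{operator} vanishes when $U_0$ is large, because $\pi_{U,\xi}=0$. Hence $\Delta\one_K$ annihilates $\pi^I$.

The hypothesis on $\pi$ is stable under conjugation by $G^{\ad}(\Q_p)$. So $\Delta\one_{K'}$ also annihilates $\pi^I$ whenever $K'$ is the conjugate of $K$ by an element of $G^{\ad}(\Q_p)$ normalizing $I$. It now suffices to show that $\Delta_+$ lies in the two-sided ideal generated by these $\one_{K'}$.

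Suppose first that $G$ is adjoint. Then $X_*(T_s)$ is the weight lattice of a reduced root system with Weyl group $W$. Let $x_i\in\mathcal R$ correspond to its fundamental weights, and let $m_i$ be their orbit sums. In $\mathcal R\otimes\mathcal R$, write
\[
m_i(x)-m_i(y)=\sum_jg_{ij}(x,y)(x_j-y_j),\qquad\det(g_{ij})=\sum_la_l(x)b_l(y).
\]
At $y=wx$ with $w\neq1$, the matrix $(g_{ij})$ kills a nonzero vector, so its determinant vanishes. At $y=x$, the determinant is the Jacobian of the $m_i$. The product of this Jacobian with $\prod x_i$ is anti-invariant with highest term $\prod x_i$. It is therefore the Weyl denominator, and equals $\delta$ up to a unit. After multiplying the $a_l$ by a unit, we have
\[
\sum_la_l\,w(b_l)=\begin{cases}\delta&\text{if }w=1,\\0&\text{otherwise.}\end{cases}
\]
By \eqref{macdonald}, the elements $\sum_la_l\one_Kb_l$ and $p^{\dim U}\Delta_+$ act in the same way on the faithful module $\cH\one_K=\mathcal R\one_K$. They are therefore equal.

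For general $G$, consider this identity in the algebra $\cH^{\ad}$ of the adjoint group. That algebra is graded by the group of elements $\tau$ of length zero, with components $\cH_{\mathrm{aff}}T_\tau$. Here $\cH_{\mathrm{aff}}\subset\cH$ is the subalgebra of the affine Weyl group, which contains $\Delta_+$ and $\one_K$. Taking the component of degree $1$ gives
\[
\Delta_+\in\sum_\tau\cH_{\mathrm{aff}}\,(T_\tau\one_KT_\tau^{-1})\,\cH_{\mathrm{aff}} .
\]
Since $T_\tau\one_KT_\tau^{-1}=\one_{\tau K\tau^{-1}}$, this is what we need.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{torsion}]
Write $\Sh_J$ for $\Sh_{K^pJ}$, and let $j<d$. By Theorem~\ref{main} and Proposition~\ref{hecke},
\begin{equation}\label{killed}
\Delta^2\text{ annihilates }H^b(k)^I\text{ for all }b<d .
\end{equation}

We claim that $\Delta$ acts nilpotently on $H^j(\Sh_I,k)$. If not, this space contains an eigencharacter $\chi$ of $\mathcal R$ with $\chi(\Delta)\neq0$. Such a character is determined by its values on the operators $[I\lambda(p)I]$ with $\lambda$ dominant.

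The cover $\Sh_{I^+}\to\Sh_I$ is Galois, and its group $\overline T$ is a quotient of $T(\F_p)$. The correspondences $[I\lambda(p)I]$ lift to the correspondences $[I^+\lambda(p)I^+]$, which commute with each other and with $\overline T$. They therefore act on the Hochschild--Serre spectral sequence of the cover. So for some $b\leq j$, the generalized $\chi$-eigenspace in $H^b(\Sh_{I^+},k)=H^b(k)^{I^+}$ has nonzero $\overline T$-cohomology. As $\overline T$ is abelian, this eigenspace has nonzero $\overline T$-invariants. Thus $\chi$ occurs in $H^b(k)^I$, contradicting \eqref{killed}. This proves the claim.

Let $\Delta^m$ annihilate $H^j(\Sh_I,k)$. For $r\in\mathcal R$, consider the composite
\[
H^j(\Sh_K,k)\xrightarrow{\ \mathrm{res}\ }H^j(\Sh_I,k)\xrightarrow{\ r\ }H^j(\Sh_I,k)\xrightarrow{\ \mathrm{tr}\ }H^j(\Sh_K,k).
\]
By \eqref{macdonald}, it is the spherical Hecke operator $p^{\dim U}\sum_ww(r\Delta_+/\delta)$. For $r=\Delta^m\Delta_-$, the composite is zero and the operator is $p^{\dim U}\Delta^{m+1}$. Since $\Delta\notin\mathfrak m$, we conclude that $H^j(\Sh_K,k)_{\mathfrak m}=0$.

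Finally, $\widehat\g/\widehat{\mathfrak t}$ is self-dual, so the Hecke operator $\Delta$ is its own transpose. The assertion on $H_c$ follows by Poincar\'e duality. This completes the proof of the theorem.
\end{proof}

\end{document}
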